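\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,url}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\SR}{\mathscr{R}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cat}[2]{(#1\,|\,#2)}

\begin{document}

\title{Infinite Staircases and Reflexive Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

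\begin{abstract}
This article classifies sharp infinite staircases for 4-dimensional convex toric domains and closed rational symplectic 4-manifolds: the only ones are those which Casals and Vianna obtained by toric mutations. We also prove the conjecture of Cristofaro-Gardiner, Holm, Mandini and Pires that a rational convex toric domain with an infinite staircase comes from a reflexive polygon. Answering a question of Cristofaro-Gardiner, Magill and McDuff, we show that an infinite staircase never accumulates at a rational number. The arithmetic input is a one-sided unboundedness theorem for sums of fractional parts.
\end{abstract}

\maketitle

\section{Introduction}

The contribution of this article is a converse to the known constructions of infinite staircases. R.~Casals and R.~Vianna \cite[Theorem 1.4]{CV} used polytope mutations to produce infinite sequences of volume-filling ellipsoid embeddings into nine symplectic domains, and recorded the conjecture that their list is complete. We prove that it is complete among all convex toric domains, with no rationality or finiteness hypothesis. We also prove the reflexive polygon conjecture of \cite{CGHMP}, which concerns staircases that need not be sharp, and we obtain both results for closed rational surfaces. These arguments occupy Sections \ref{sec:prelim} and \ref{sec:class}.

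The proofs depend on a result in Diophantine approximation, about the fractional parts of the multiples of two conjugate quadratic irrationals. It is established in Section \ref{sec:frac}, which can be read on its own.

\subsection{Context and Results}
By a \emph{target} $(X,\omega)$ we mean one of the following.
\begin{itemize}
\item[-] A \emph{convex toric domain} $X_\Omega=\{z\in\C^2:(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\}$, where $\Omega\subseteq\R^2_{\geq0}$ is any compact convex set with non-empty interior.
\item[-] A \emph{closed rational surface}, i.e.\ a product of two symplectic spheres or a symplectic blow-up $Bl_n(\CP^2)$, $n\geq0$.
\end{itemize}
A target has a \emph{weight vector} $\bb=(b;b_1,b_2,\ldots)$, recalled in Subsection \ref{ssec:obstructions}. For a blow-up, it lists the areas of the line and of the exceptional spheres. The volume and the perimeter of $X$ are
\[
V=b^2-\sum b_i^2,\qquad P=3b-\sum b_i .
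\]
We say that $X$ has \emph{rational weights} if $\bb$ is a real multiple of an integer vector; in that case only finitely many $b_i$ are non-zero.

Write $E(1,a)=\{\pi|z_1|^2+\pi|z_2|^2/a\leq1\}$. The ellipsoid embedding function and its volume bound are
\[
c_X(a)=\inf\{\sigma: E(1,a)\mbox{ embeds symplectically in }(X,\sigma\omega)\}\ \geq\ v(a):=\sqrt{a/V},\qquad a\geq1 .
\]

\begin{definition}\label{def:stairs}
A point $a$ is \emph{sharp} if $c_X(a)=v(a)$. The target $X$ has an \emph{infinite staircase} if $c_X$ has infinitely many non-smooth points. It has a \emph{sharp infinite staircase} if there is a bounded sequence $s_1<s_2<\cdots$ whose terms are exactly the sharp points in $[s_1,\lim s_n)$.\hfill$\Box$
\end{definition}

The last notion is that of \cite[Definition 1.1]{CV}. The first staircase was discovered by D.~McDuff and F.~Schlenk \cite{MS} for the ball, and further ones were found in \cite{FM,CGK}. Consider the two sets of weight vectors
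\[
\SR^\sharp=\{(3),\ (4;2,2),\ (3;1,1,1),\ (3;1,1,1,1)\},\qquad \SR=\SR^\sharp\cup\{(3;1),\ (3;1,1)\}.
\]
We say that $X$ has \emph{type} $\bb'$ if its weight vector is taken to $\bb'$ by rescaling and finitely many permutations and Cremona moves. The type determines $c_X$ up to a constant factor. The nine domains of \cite{CV} have types in $\SR^\sharp$. D.~Cristofaro-Gardiner, T.~Holm, A.~Mandini and A.~R.~Pires \cite{CGHMP} proved that all six types in $\SR$ have infinite staircases. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a target.
\begin{itemize}
\item[(a)] $X$ has a sharp infinite staircase if and only if it has type in $\SR^\sharp$.
\item[(b)] Suppose that $X$ has rational weights. Then $X$ has an infinite staircase if and only if it has type in $\SR$. For every other such $X$, the ray $[1,\infty)$ is a finite union of intervals on each of which $c_X$ is affine or equal to $v$.
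\item[(c)] If $X$ has an infinite staircase, then its accumulation point is irrational.
\end{itemize}
\end{thm}

Part (c) answers a question of Cristofaro-Gardiner, Magill and McDuff \cite[Section 1.4]{CMM}. Part (b) has the following geometric form. Recall that a convex lattice polygon is \emph{reflexive} if it has exactly one interior lattice point.

\begin{cor}\label{cor:reflexive}
A convex toric domain $X_\Omega$ with rational weights has an infinite staircase if and only if $\Omega$ is, up to scaling and translation, a reflexive polygon with at least five boundary lattice points.

A closed rational surface with rational weights has an infinite staircase if and only if it is a monotone $\CP^1\times\CP^1$ or a monotone $Bl_n(\CP^2)$ with $n\leq4$.
\end{cor}

The first statement proves the conjecture of \cite[Section 1.2]{CGHMP}. Up to integral affine equivalence there are twelve such polygons. Nine of them have type in $\SR^\sharp$, and these are the polygons of \cite{CV}.

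\begin{remark}
Rationality cannot be dropped from Theorem \ref{thm:main}(b). Many irrational polydisks and one-point blow-ups have infinite staircases \cite{Usher,BHM,MMW}, and we do not classify irrational examples. Theorem \ref{thm:main}(a) shows that none of them is sharp, and the next corollary shows that they are rare.\hfill$\Box$
\end{remark}

\begin{cor}\label{cor:dense}
For each $n\geq1$, the classes with an infinite staircase form a nowhere dense subset of the symplectic cone of $Bl_n(\CP^2)$.
\end{cor}

Our second theorem is the arithmetic ingredient. Let $\{x\}$ denote the fractional part of $x$, and set
\[
\psi(x)=\{x\}-\tfrac12,\qquad S(\theta,u)=\sum_{1\leq j\leq u}\psi(j\theta).
\]

\begin{thm}\label{thm:main2}
Let $\theta,\theta'$ be conjugate real quadratic irrationals with $\theta+\theta'\notin\Z$. Then the sequence $S(\theta,n)+S(\theta',n)$ is neither bounded above nor bounded below.
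\end{thm}

\noindent{\bf Organization.} Section \ref{sec:prelim} collects the facts we need on exceptional classes and weight sequences. Section \ref{sec:class} deduces Theorem \ref{thm:main} and its corollaries from Theorem \ref{thm:main2}, which is proved in Section \ref{sec:frac}.\hfill$\Box$

\medskip

\noindent{\bf Relation to earlier work.} The existence statements in Theorem \ref{thm:main} are due to \cite{CV,CGHMP} and their predecessors; what is new here is the converse statements and part (c). Parts (b) and (c) were known for ellipsoids \cite{CG22,CMM} and for one-point blow-ups \cite{MPW}; see \cite{Magill} for recent work on the latter. The accumulation point theorem, which we reprove in the form we need as Proposition \ref{prop:acc}, comes from \cite{CGHMP,CMM}. That sharp points below the accumulation point are rational was shown for toric domains in \cite[Section 1.2]{CMM}.

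The plan of attacking the conjecture by counting lattice points in an irrational triangle, and its link with the sums of Hardy and Littlewood, are due to \cite{CGHMP}. W.~Duke \cite{Duke} proved that the \emph{absolute value} of $S(\theta,n)+S(\theta',n)$ is unbounded whenever $\theta$ is irrational and $\theta+\theta'\in\Q\setminus\Z$. In our argument a symplectic embedding yields only an upper bound for this sum, which is why Theorem \ref{thm:main2} is required. The proof of Theorem \ref{thm:main}(c) adapts a standard device from the theory of Seshadri constants, namely that a submaximal curve is a component of any sufficiently singular divisor; compare \cite{DHKRS,Evans}.\hfill$\Box$


\section{Preliminaries}\label{sec:prelim}

This section translates the embedding problem into linear algebra. The material is largely standard. We include proofs of the lemmas, in part because we allow infinitely many weights.

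\subsection{Classes and Cremona Moves}
A \emph{class} is a vector $L=(d;x)$, where $d\in\R$ is the \emph{degree} and $x$ is an absolutely summable real sequence on a countably infinite index set. Trailing zeros are omitted. The class is \emph{integral} if all its entries are integers. With $\ip{\cdot}{\cdot}$ and $|\cdot|$ the Euclidean product and norm, put
\[
L\cdot L'=dd'-\ip{x}{x'},\qquad \kappa(L)=3d-\sum x_i,
\]
\[
\ind(L)=L^2+\kappa(L)=d(d+3)-\sum x_i(x_i+1).
\]
The \emph{Cremona move} adds $d-x_1-x_2-x_3$ to each of $d,x_1,x_2,x_3$. Two classes are \emph{equivalent} if they are related by finitely many Cremona moves and permutations of the $x_i$. These operations preserve the product, $\kappa$ and integrality.

A class is \emph{exceptional} if it is equivalent to $(0;-1)$. These are the classes of symplectic exceptional spheres in blow-ups of $\CP^2$, and two distinct exceptional classes have non-negative product \cite{LiLi,MS}. An exceptional class $(d;x)$ satisfies $|x|^2=d^2+1$ and $\sum x_i=3d-1$. Unless it is a permutation of $(0;-1)$, it has $d\geq1$ and $0\leq x_i\leq d$.

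A class $L=(d;x)$ is \emph{nef} if $d\geq|x|$ and $L\cdot\bE\geq0$ for all exceptional $\bE$. A nef class has $x_i\geq0$, and nefness is invariant under equivalence. By the Cauchy--Schwarz inequality two nef classes have non-negative product, and the product is positive if one has positive square and the other is non-zero.

We call $L$ \emph{ordered} if $x_1\geq x_2\geq x_3\geq x_i\geq0$ for all $i\geq4$, and \emph{reduced} if in addition $d\geq x_1+x_2+x_3$. Every integral nef class is equivalent to a reduced one, by descent on $d$. Expanding the right-hand side verifies the following identity, a form of Noether's inequality:
\begin{equation}\label{eq:noether}
\begin{split}
L^2={}&d(d-x_1-x_2-x_3)+(d-x_1)(x_1-x_3)+(d-x_2)(x_2-x_3)\\
&+x_3\,\kappa(L)+\sum_{i\geq4}x_i(x_3-x_i).
\end{split}
\end{equation}

\begin{lemma}\label{lem:decomp}
An integral class $B=(d;x)$ with $d\geq0$ and $\ind(B)\geq0$ is the sum of a nef class, possibly zero, and finitely many exceptional classes. In particular $B\cdot L\geq0$ for every nef class $L$.
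\end{lemma}

\begin{proof}
We use induction on $d$. Replacing a negative entry by $0$ subtracts a positive multiple of an exceptional class and does not lower the index. So we may assume that $B$ is ordered. Let $s=x_1+x_2+x_3$. Then $s(s+3)/3\leq\sum x_i(x_i+1)\leq d(d+3)$, which forces $s\leq2d$. If $s>d$, the Cremona move gives a class of degree $2d-s\in[0,d)$, and the inductive hypothesis applies.

If $s\leq d$, then $B$ is nef. Indeed, $B^2\geq0$ follows from \eqref{eq:noether} when $\kappa(B)\geq0$, and from $\ind(B)\geq0$ otherwise. An exceptional class $(e;y)$ with $e\geq1$ has $0\leq y_i\leq e$ and $\sum y_i<3e$, so $\ip{x}{y}\leq es\leq ed$.
\end{proof}

\begin{lemma}\label{lem:fibre}
A nef class $L$ with $L^2=0$ and $\kappa(L)=2$ is equivalent to $(1;1)$. In particular, it is integral and primitive.
\end{lemma}

\begin{proof}
Order $L=(d;x)$ and put $f=d-x_1\geq0$. If $f=0$, then $L=(d;d)$ and $d=1$. Suppose that $f>0$. Pairing with the exceptional class $(1;1,1)$ shows that $x_i\leq f$ for $i\geq2$. Hence
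\[
0=L^2\geq f(d+x_1)-f(3d-2-x_1)=2f(1-f),
\]
so $f\geq1$. Also $d^2=\sum x_i^2\leq3dx_1$, so $x_1\geq d/3$. Now \eqref{eq:noether} gives
\[
d(x_1+x_2+x_3-d)\geq f(x_1-x_3)+2x_3\geq x_1\geq d/3 .
\]
Thus the Cremona move lowers the degree by at least $1/3$. Nef classes have non-negative degree, so we reach the case $f=0$ after finitely many moves.
\end{proof}

\subsection{Weight Sequences}
For $x,y\geq0$, the \emph{weight sequence} $w(x,y)=w(y,x)$ is defined by the Euclidean algorithm: $w(x,0)$ is the zero sequence, and $w(x,y)=(x,w(x,y-x))$ if $0<x\leq y$. We set $w(a)=w(1,a)$. The following properties are standard \cite{McD09,MS}. The sequence is non-increasing and $|w(x,y)|^2=xy$. Each entry $w_i(a)$ is a continuous piecewise affine function of $a$ with finitely many pieces. If $y/x$ is irrational, then all entries are positive and their sum is $x+y$. If $p,q$ are coprime positive integers, then $w(q,p)$ has finitely many non-zero entries, the last one is $1$, and their sum is $p+q-1$. The number of non-zero entries is the \emph{length}.

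\begin{lemma}\label{lem:near}
Let $p,q$ be coprime positive integers, and let $W=w(q,p)$ have length $\ell$. If $y/x$ is close enough to $p/q$, then $\ip{W}{w(x,y)}=\min(px,qy)$, and the entries of $w(x,y)$ after the first $\ell$ form the sequence $w(|px-qy|,w_\ell(x,y))$.
\end{lemma}

\begin{proof}
This is clear for $p=q=1$. Otherwise we may assume that $q<p$, and hence $x<y$. One step of the algorithm replaces $(q,p)$ by $(q,p-q)$ and $(x,y)$ by $(x,y-x)$. This preserves $px-qy$ and lowers both sides of the asserted equality by $qx$. We conclude by induction on $\ell$.
\end{proof}

For $x,y>0$ and $t\in\R$, let $N_{x,y}(t)$ be the number of $(i,j)\in\Z_{\geq0}^2$ with $ix+jy\leq t$. The next lemma is a form of the fact that an ellipsoid has the same ECH capacities as the union of its weight balls \cite{McD11}.

\begin{lemma}\label{lem:count}
If $y/x$ is irrational, there is a finitely supported sequence $m$ of non-negative integers with $\sum m_i(m_i+1)=2N_{x,y}(t)$ and $\ip{m}{w(x,y)}>t$.
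\end{lemma}

\begin{proof}
We use induction on $N_{x,y}(t)$. If $t<0$, take $m=0$. Otherwise assume that $x<y$, and put $m_1=\lfloor t/y\rfloor+1$. All the $m_1(m_1+1)/2$ points with $i+j<m_1$ are counted by $N_{x,y}(t)$. The map $(i,j)\mapsto(i+j-m_1,j)$ injects the other counted points into those counted by $N_{x,y-x}(t-m_1x)$. It is onto, because the latter points satisfy $j(y-x)\leq t-m_1x<m_1(y-x)$, and so $j<m_1$. The inductive hypothesis for $N_{x,y-x}(t-m_1x)$ supplies $m_2,m_3,\ldots$
\end{proof}

Now let $a$ be rational and let $w=w(a)$ have length $n$. For each $i<n$ there is a unique $k(i)\leq n$ with $w_i=w_{i+1}+\cdots+w_{k(i)}$. If $w_{i+1}=w_i$, then $k(i)=i+1$. Otherwise the sum runs over the next block of equal weights, together with the first weight after that block if it is non-zero. In terms of the standard basis $e_r$, set
\[
u_i=e_i-e_{i+1}-\cdots-e_{k(i)},\qquad 1\leq i<n .
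\]
An integer sequence $m$ is \emph{consistent} if $\ip{m}{u_i}\geq0$ for all $i$. These are the proximity inequalities of Enriques, and part (i) below is his unloading procedure \cite{Casas}.

\begin{lemma}\label{lem:unload}
Let $m,m'$ be finitely supported integer sequences.
\begin{itemize}
\item[(i)] If $\ip{m}{u_i}<0$, then replacing $m$ by $m+u_i$ preserves $\ip{m}{w}$, increases $(m_1,\ldots,m_n)$ in the lexicographic order, and does not increase $\sum m_r(m_r+1)$.
\item[(ii)] If $m,m'$ are consistent and $m'\in\Z^n$, then $a\ip{m}{m'}\geq\ip{m}{w}\ip{m'}{w}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), note that $\ip{u_i}{w}=0$ and that $\sum m_r(m_r+1)$ changes by $2\ip{m}{u_i}+2\leq0$.

For (ii), let $i<j<n$. If $j<k(i)-1$, then $w_j=w_{j+1}$ and $k(j)=j+1$. It follows that $\ip{u_i}{u_j}$ is $-1$ if $j=k(i)$, and is $0$ otherwise. The $u_i$ form a basis of $w^\perp\subseteq\R^n$, so we can write
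\[
m'=\frac{\ip{m'}{w}}{a}\,w+u^+-u^-,
\]
where $u^+$ and $u^-$ are non-negative combinations of disjoint sets of the $u_i$. Then $0\leq\ip{m'}{u^-}\leq-|u^-|^2$, so $u^-=0$. Taking the product with $m$ gives the inequality.
\end{proof}

\subsection{Obstructions to Ellipsoid Embeddings}\label{ssec:obstructions}
Up to translation, a convex region $\Omega$ is obtained from the triangle with vertices $(0,0),(b,0),(0,b)$ by a finite or infinite sequence of corner cuts. Each cut removes a triangle integral affine equivalent to the standard one of size $b_i$. This defines the weight vector of $X_\Omega$. Then $V$ is twice the area of $\Omega$ and $P$ is its affine perimeter; in particular $\sum b_i<\infty$ \cite{CMM}. A closed rational surface is either a product of spheres of areas $b_1,b_2$, in which case $\bb=(b_1+b_2;b_1,b_2)$, or it is the blow-up of $\CP^2$ associated with a reduced vector of areas $\bb$ \cite{KK}. We always list the $b_i$ in non-increasing order, padded with zeros.

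For a class $A$ and a sequence $z$, let $\cat{A}{z}$ be the class obtained by adjoining the entries of $z$ to those of $A$. We use the following known criterion.

\begin{thm}[\cite{McD09,McD11,CG19,CGHMP,CMM}]\label{thm:criterion}
The weight vector $\bb$ of a target $X$ is nef. For rational $a\geq1$ and $\lambda>0$, we have $c_X(a)\leq1/\lambda$ if and only if $\cat{\bb}{\lambda w(a)}$ is nef.
\end{thm}

Indeed, both conditions say that open balls of sizes $b_i$ and $\lambda w_j(a)$ embed disjointly in the ball of size $b$. For the first condition this is McDuff's reduction to ball packings. See \cite{CG19} and \cite[Section 1.2]{CMM} for toric domains. For closed targets see \cite{McD09,McD11,CGHMP}, together with the uniqueness of blow-ups \cite{McD98}. For the second condition it is the solution of the ball packing problem \cite{MP,Biran,LiLiu}. The connectedness of the space of packings \cite{McD98} allows one to pass from finitely many balls to countably many.

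An \emph{obstruction} is an exceptional class $\bE=\cat{A}{m}$, with $A=(d;\widetilde m)$, such that $d\geq1$ and $m\neq0$. Its \emph{area} is $t(\bE)=\bb\cdot A$. Since $A^2=|m|^2-1\geq0$, we have $|\widetilde m|\leq d$, and so
\begin{equation}\label{eq:area}
\rho d\leq t(\bE)\leq bd,\qquad\mbox{where }\rho=b-\sqrt{b^2-V}>0 .
\end{equation}
The reverse Cauchy--Schwarz inequality gives $|m|^2-1=A^2\leq t(\bE)^2/V$. Therefore
\begin{equation}\label{eq:mu}
\mu_\bE(a):=\frac{\ip{m}{w(a)}}{t(\bE)}\ \leq\ v(a)\sqrt{1+V/t(\bE)^2}.
\end{equation}
For rational $a$, Theorem \ref{thm:criterion} says that $c_X(a)$ is the supremum of $v(a)$ and all the $\mu_\bE(a)$.

Call $\bE$ \emph{sorted} if $\widetilde m$ and $m$ are non-increasing. Sorting does not increase $t(\bE)$ and does not decrease $\mu_\bE$. By \eqref{eq:area}, only finitely many sorted obstructions have area at most $T$. Let $c^T$ be the maximum of $v$ and their functions $\mu_\bE$. Then
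\[
c^T\leq c_X\leq\max\big(c^T,\ v\sqrt{1+V/T^2}\big)
\]
at rational points, and hence everywhere by continuity. It follows that Theorem \ref{thm:criterion} holds for all real $a\geq1$. It also follows that, whenever $c_X(a)>v(a)$, we have $c_X(a)=\mu_\bE(a)$ for some sorted obstruction $\bE$.

\begin{definition}
The function $c_X$ is \emph{tame} at $a_*$ if, for some $T$, it coincides with $c^T$ in a neighborhood of $a_*$ in $[1,\infty)$.\hfill$\Box$
\end{definition}

\begin{remark}\label{rmk:tame}
The ray $[1,\infty)$ is a finite union of intervals on which $c^T$ is affine or equal to $v$. Hence $c_X$ is not tame at a limit of distinct non-smooth points, nor at the limit of a sharp infinite staircase. Moreover $\mu_\bE\leq3d/t(\bE)\leq3/\rho$, so $c_X=v$ for large $a$. Thus the non-smooth points form a bounded set, and if $c_X$ is tame everywhere then $c_X=c^T$ for a single $T$.\hfill$\Box$
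\end{remark}


\section{Classification of Infinite Staircases}\label{sec:class}

Here we prove Theorem \ref{thm:main}, taking Theorem \ref{thm:main2} for granted. The equation
\begin{equation}\label{eq:acc}
1+a=P\,v(a)
\end{equation}
has a solution $a_0\geq1$ exactly when $P\geq2\sqrt V$. This solution is unique, and $1+a<Pv(a)$ for $1\leq a<a_0$. We first show that tameness can fail only at $a_0$, and only if $a_0$ is sharp and irrational. We then determine when this happens for rational weights. Finally, we show that a sharp point below $a_0$ forces the weights to be rational.

\subsection{The Accumulation Point}
The following is a version of the accumulation point theorem of \cite{CGHMP,CMM}. The proof uses the error vector of \cite{MS} and treats all targets at once.

\begin{prop}\label{prop:acc}
If $c_X$ is not tame at $a_*$, then $a_*$ is sharp and solves \eqref{eq:acc}.
\end{prop}

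\begin{proof}
For each $k\geq1$ the open set $\{c_X>c^k\}$ has $a_*$ in its closure. So there are irrational numbers $a_k\to a_*$ and sorted obstructions $\bE_k$ with $t(\bE_k)>k$ and $c_X(a_k)=\mu_{\bE_k}(a_k)>v(a_k)$. By \eqref{eq:mu}, the point $a_*$ is sharp.

Suppressing $k$, write $\bE_k=(d;y)=\cat{A}{m}$ and $\cat{\bb}{w(a_k)/v(a_k)}=(b;x)$. Then $d\to\infty$ by \eqref{eq:area}. We have $|x|=b$, $|y|^2=d^2+1$ and $\ip{x}{y}>bd$, whence
\begin{equation}\label{eq:error}
\Big|y-\frac db\,x\Big|<1 .
\end{equation}
The sequence $y$ has sum $3d-1$ and fewer than $3d$ non-zero entries. By \eqref{eq:error},
\[
\Big|3d-1-\frac db\sum_{y_r\neq0}x_r\Big|\leq\sqrt{3d},\qquad\mbox{so}\qquad\sum_{y_r\neq0}x_r\longrightarrow3b .
\]
The sum of all the $x_r$ is $3b-P+(1+a_k)/v(a_k)$. It therefore suffices to prove that $\sum_{y_r=0}x_r\to0$. By \eqref{eq:error}, each term of this sum is less than $b/d$. As $\sum b_i<\infty$, the contribution of the $b_i$ tends to zero. Let $n_k$ be the number of non-zero entries of $m$. We know that $w_{n_k+1}(a_k)\to0$, and it remains to prove that
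\[
\tau_k:=\sum_{i>n_k}w_i(a_k)\longrightarrow0 .
\]

Suppose that $a_*$ is irrational. All the $w_i(a_*)$ are positive, so $n_k\to\infty$. For each fixed $n$ we get $\limsup\tau_k\leq1+a_*-\sum_{i\leq n}w_i(a_*)$, and the right-hand side tends to zero as $n\to\infty$.

Suppose that $a_*=p/q$ in lowest terms, and let $\ell$ be the length of $w(a_*)$. We claim that $n_k\geq\ell+2$ for large $k$. If not, pass to a subsequence with $n_k\leq\ell+1$ and with all $a_k$ on one side of $a_*$. Choose $a'$ on that side such that $w_1,\ldots,w_{\ell+1}$ are affine between $a_*$ and $a'$. On this interval $\mu_{\bE_k}$ is affine, it is at most $v$ at $a_*$, and it exceeds $v$ at $a_k$. Since $v$ is strictly concave,
\[
\liminf\mu_{\bE_k}(a')\geq v(a_*)+v'(a_*)(a'-a_*)>v(a').
\]
This contradicts \eqref{eq:mu} and proves the claim.

By Lemma \ref{lem:near}, the first $\ell$ entries of $w(a_k)$ are followed by a long block of entries equal to $\eta=|p-qa_k|$, and the entries after that block have sum less than $2\eta$. By the claim, $m$ is non-zero at two places in the block. A non-zero entry and a zero entry of $m$ within the block together contribute at least $1/2$ to $|y-\frac dbx|^2$. So \eqref{eq:error} shows that $m$ vanishes at most once in the block. Hence $\tau_k<3\eta\to0$.
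\end{proof}

\subsection{Rational Accumulation Points}
A rational $a_0$ can be sharp, so Proposition \ref{prop:acc} does not exclude it. In this situation we find one class which contains, as a summand, an optimal obstruction at any given nearby point.

\begin{prop}\label{prop:rational}
Suppose that $a_0=p/q$, in lowest terms, is sharp. Rescale $X$ so that $V=4pq$, and let $W=w(q,p)$. Then $P=2(p+q)$, the class $\cat{\bb}{2W}$ is integral and primitive, and $c_X=c^V$ near $a_0$. In particular $c_X$ is tame at $a_0$.
\end{prop}

\begin{proof}
We have $v(a_0)=1/(2q)$, so \eqref{eq:acc} gives $P=2(p+q)$. The class $\cat{\bb}{w(a_0)/v(a_0)}=\cat{\bb}{2W}$ is nef, has square zero, and has $\kappa=P-2(p+q-1)=2$. By Lemma \ref{lem:fibre} it is integral and primitive.

Fix a neighborhood of $a_0$ in which Lemma \ref{lem:near} applies and gives $w_{\ell+1}(a)=|p-qa|$, where $\ell$ is the length of $W$. Let $a$ be a rational point of this neighborhood with $c_X(a)>v(a)$, and let $w=w(a)$ have length $n>\ell$. By continuity, it suffices to find an obstruction $\bE$ with $\mu_\bE(a)=c_X(a)$ and $t(\bE)\leq V$.

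\emph{Step 1: an auxiliary class.} Consider $m'=(2W_1,\ldots,2W_\ell,1,0,\ldots,0)\in\Z^n$. Then
\[
\sum m'_r(m'_r+1)=4pq+2(p+q-1)+2=V+P,
\]
\[
\ip{m'}{w}=2\min(p,qa)+|p-qa|=p+qa\geq\sqrt{aV}.
\]
Apply Lemma \ref{lem:unload}(i) to $m'$ as long as possible. The process stops, since only finitely many vectors in $\Z^n$ have $\sum m_r(m_r+1)\leq V+P$. We obtain a consistent vector, still denoted by $m'$, with
\begin{equation}\label{eq:aux}
\ind\cat{\bb}{m'}\geq0,\qquad\ip{m'}{w}\geq\sqrt{aV}.
\end{equation}

\emph{Step 2: a consistent optimal obstruction.} The class $L=\cat{\bb}{w/c_X(a)}$ is nef and $L^2>0$. An obstruction $\bE$ has $\mu_\bE(a)=c_X(a)$ exactly when $L\cdot\bE=0$, and such obstructions exist. Their areas are positive integers. Among those of least area, sorted or not, choose $\bE=\cat{A}{m}$ with $(m_1,\ldots,m_n)$ lexicographically largest. This is possible by \eqref{eq:area}. We claim that $m$ is consistent.

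Suppose that $\ip{m}{u_i}<0$. By Lemma \ref{lem:unload}(i), the class $B=\cat{A}{m+u_i}$ satisfies $\ind(B)\geq\ind(\bE)=0$ and $L\cdot B=0$. Decompose $B$ by Lemma \ref{lem:decomp}. All summands are orthogonal to $L$, and since $L^2>0$ the nef summand is zero. An exceptional summand which is not an obstruction is either $\cat{A'}{0}$ with $\bb\cdot A'=0$, or $\cat{0}{-e_j}$ with $j>n$. Such summands contribute neither to $\bb\cdot A$ nor to the first $n$ entries of $m+u_i$. So the areas of the obstructions among the summands add up to $t(\bE)$. By minimality there is exactly one of them. It has area $t(\bE)$, and its first $n$ multiplicities are those of $m+u_i$. This contradicts the choice of $\bE$.

\emph{Step 3: the area bound.} By Lemma \ref{lem:unload}(ii) and \eqref{eq:aux},
\[
\bE\cdot\cat{\bb}{m'}=t(\bE)-\ip{m}{m'}\leq t(\bE)-\frac{t(\bE)c_X(a)\sqrt{aV}}{a}=t(\bE)\Big(1-\frac{c_X(a)}{v(a)}\Big)<0 .
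\]
The class $\bE$ has non-negative product with nef classes and with all other exceptional classes. Hence it is one of the summands when $\cat{\bb}{m'}$ is decomposed by Lemma \ref{lem:decomp}. Pairing that decomposition with the nef class $\cat{\bb}{0}$ gives $t(\bE)\leq V$.
\end{proof}

\begin{example}
The ellipsoid $E(3,4)$ has $\bb=(4;1,1,1,1)$, $V=12$, $P=8$ and $a_0=3$. The blow-up with $\bb=(5;1)$ has $V=24$, $P=14$ and $a_0=6$. In both cases $a_0$ is sharp, and Proposition \ref{prop:rational} recovers the absence of a staircase, known from \cite{CG22,BHM}.\hfill$\Box$
\end{example}

\subsection{Arithmetic of Irrational Accumulation Points}
The next proposition is the only place where Theorem \ref{thm:main2} is used.

\begin{prop}\label{prop:divides}
Suppose that $\bb$ is integral and primitive, and that $a_0$ is irrational and sharp. Then $V$ divides $P$.
\end{prop}

\begin{proof}
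Set $\alpha=1/v(a_0)$ and $\beta=a_0\alpha$. Then $\alpha\beta=V$, and $\alpha+\beta=P$ by \eqref{eq:acc}. Since $\beta/\alpha$ is irrational, $\alpha$ and $\beta$ are conjugate quadratic irrationals. Since $a_0$ is sharp, the class $L=\cat{\bb}{w(\alpha,\beta)}$ is nef. Write $N=N_{\alpha,\beta}$.

Let $A$ be an integral class of non-negative degree, and put $t=\bb\cdot A$. The sequence $m$ of Lemma \ref{lem:count} satisfies $L\cdot\cat{A}{m}<0$. By Lemma \ref{lem:decomp} we must have $\ind\cat{A}{m}<0$, that is,
\begin{equation}\label{eq:RR}
2N(t)>\ind(A).
\end{equation}
As $\bb$ is primitive, there is an integral class $A_1$ with $\bb\cdot A_1=1$. Write a large integer $t$ as $kV+r$ with $0\leq r<V$, and take $A=k\bb+rA_1$. This class has positive degree, $\bb\cdot A=t$, and
\[
\ind(A)=k^2V+2kr+kP+O(1)=\frac{t(t+P)}{V}+O(1).
\]
By \eqref{eq:RR}, the remainder
\[
R(t)=N(t)-\frac{t(t+P)}{2V}
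\]
is bounded below on the integers $t>-P$.

Because $\alpha+\beta=P$, translation by $(1,1)$ identifies the points counted by $N(t-P)$ with those points counted by $N(t)$ which lie off the axes. For $t\geq1$ this gives
\[
N(t)-N(t-P)=1+\lfloor t/\alpha\rfloor+\lfloor t/\beta\rfloor=\frac{tP}{V}-\psi(t/\alpha)-\psi(t/\beta).
\]
Equivalently, $R(t-P)-R(t)=\psi(t/\alpha)+\psi(t/\beta)$. Summing over $1\leq t\leq n$ yields
\[
S(1/\alpha,n)+S(1/\beta,n)=\sum_{t=1-P}^{0}R(t)-\sum_{t=n+1-P}^{n}R(t),
\]
which is bounded above. By Theorem \ref{thm:main2}, the number $1/\alpha+1/\beta=P/V$ is an integer.
\end{proof}

\begin{lemma}\label{lem:list}
Let $\bb$ be a reduced integral class such that $V>0$, $P>2\sqrt V$ and $V$ divides $P$. Then $\bb$ is proportional to a member of $\SR$, and $V\leq9$.
\end{lemma}

\begin{proof}
We have $V\leq P$ and $b>b_1$, and all terms on the right of \eqref{eq:noether} are non-negative. If $b_3\geq1$, then $b_3=1$, $V=P$, and all terms other than $b_3P$ vanish. So $b_1=b_2=1$ and $b=3$. Thus $\bb=(3;1,\ldots,1)$ with $n\geq3$ ones and $V=P=9-n$. The inequality $P>2\sqrt V$ gives $n\leq4$.

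If $b_3=0$, write $\bb=(x+y-z;y-z,x-z)$ with integers $0\leq z\leq x\leq y$ and $x\geq1$. Then
\[
V=2xy-z^2,\qquad V-P=2(x-1)(y-1)-z(z-1)-2 .
\]
If $x=1$, then $V$ divides $P-V=2$, so $y=1$ and $\bb$ is $(2;1,1)$ or $(1)$. If $x\geq2$, then
\[
0\geq V-P\geq2(x-1)(y-x)+(x-1)(x-2)-2,
\]
so $(x,y)$ is $(2,2)$, $(2,3)$ or $(3,3)$, and $z=x$ in the last two cases. The resulting vectors are $(4;2,2)$, $(3;1,1)$, $(2)$, $(3;1)$ and $(3)$.
\end{proof}

\subsection{Sharp Points Below the Accumulation Point}
The sharp points constructed in \cite{CV} are governed by Diophantine equations of Markov type. We now see that such an equation holds at every sharp point below $a_0$, for every target.

\begin{prop}\label{prop:below}
Suppose that $s\in[1,a_0)$ is sharp. Then $s$ is rational, say $s=p/q$ in lowest terms, and $X$ can be rescaled so that
\[
\bb\mbox{ is integral},\qquad V=pq,\qquad P=p+q+1 .
\]
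Consequently, the sharp points in $[1,a_0)$ can accumulate only at $a_0$.
\end{prop}

\begin{proof}
The class $L=\cat{\bb}{w(s)/v(s)}$ is nef, $L^2=0$, and $\kappa(L)\geq P-(1+s)/v(s)>0$. Rescale $X$ so that $\kappa(L)=2$. By Lemma \ref{lem:fibre}, $L$ is integral. Thus $\bb$ is integral and $w(s)$ has finite length. So $s=p/q$ and $L=\cat{\bb}{g\,w(q,p)}$, where $g=1/(qv(s))$ is a positive integer. Now
\[
2=\kappa(L)=\big(P-g(p+q)\big)+g,\qquad P-g(p+q)=P-\frac{1+s}{v(s)}>0 .
\]
Hence $g=1$ and $P=p+q+1$, and $L^2=0$ gives $V=pq$.

These equalities imply the scale-invariant relation $Pv(s)-(1+s)=1/q$. Along a sequence of distinct sharp points in $[1,a_0)$ the denominators tend to infinity, so any limit solves \eqref{eq:acc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Propositions \ref{prop:acc} and \ref{prop:rational} together show:
\begin{equation}\label{eq:key}
\mbox{if $c_X$ is not tame at $a_*$, then $a_*=a_0$, and this point is sharp and irrational.}
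\end{equation}

\noindent{\bf Part (c).} This follows from \eqref{eq:key} and Remark \ref{rmk:tame}.

\medskip

\noindent{\bf Part (b).} Rescale $X$ so that $\bb$ is integral and primitive, and suppose that $c_X$ fails to be tame somewhere. By \eqref{eq:key} and Proposition \ref{prop:divides}, $V$ divides $P$. Also $P>2\sqrt V$, because $a_0$ exists and is not $1$. Lemma \ref{lem:list}, applied to a reduced class equivalent to $\bb$, shows that $X$ has type in $\SR$. For all other types $c_X$ is tame everywhere, and Remark \ref{rmk:tame} gives the stated description of $c_X$. Conversely, the six types in $\SR$ have infinite staircases by \cite[Section 1.2]{CGHMP}.

\medskip

\noindent{\bf Part (a).} Let $(s_n)$ be a sharp infinite staircase. By Remark \ref{rmk:tame} and \eqref{eq:key}, its limit is $a_0$ and $c_X$ is not tame there. Proposition \ref{prop:below}, applied to $s_1=p/q$, shows that $X$ has rational weights. By the proof of part (b), $X$ has type in $\SR$.

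Suppose that the type is $(3;1)$ or $(3;1,1)$, and set $\delta=8$ or $\delta=7$ respectively. In the scaling of Proposition \ref{prop:below}, $\bb$ is equivalent to $k$ times this primitive vector, for a positive integer $k$. So
\[
pq=\delta k^2,\qquad p+q+1=\delta k .
\]
Since $p,q$ are coprime and $\delta$ is a prime power, one of $p,q$ is divisible by $\delta$ and the other is a square. Then $-1$ is a square modulo $\delta$, which is false. Hence $X$ has type in $\SR^\sharp$.

Conversely, for each type in $\SR^\sharp$, \cite[Theorem 1.4 and Section 3]{CV} provides infinitely many sharp points $p/q$ with $(p+q+1)^2=(P^2/V)\,pq$. These lie below $a_0$. By Proposition \ref{prop:below}, the set of all sharp points in $[1,a_0)$ is then an increasing sequence converging to $a_0$. This is a sharp infinite staircase.\hfill$\Box$

\begin{proof}[Proof of Corollary \ref{cor:reflexive}]
Every member of $\SR$ has $V=P\geq5$. Together with Lemma \ref{lem:list}, this shows that $X$ has type in $\SR$ if and only if it can be rescaled so that $\bb$ is integral and $V=P\geq5$.

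The weight vector of $X_\Omega$ is integral exactly when a translate of $\Omega$ is a lattice polygon. Indeed, cuts of integer size at lattice corners create only lattice vertices, and conversely the rational supporting lines of a lattice polygon pass through lattice points. For a lattice polygon, $P$ is the number of boundary lattice points. Pick's formula gives $V=2I+P-2$, where $I$ is the number of interior lattice points. Thus $V=P$ if and only if $\Omega$ is reflexive.

For a closed target $\bb$ is already reduced. By Lemma \ref{lem:list}, $X$ has type in $\SR$ exactly when $\bb$ is proportional to a member of $\SR$. These are the six monotone surfaces in the statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Let $U\subseteq\R^{n+1}$ be the open cone of area vectors of symplectic blow-ups. Let $Z\subseteq U$ be the set where $P\geq2\sqrt V$ and $a_0$ is sharp. By \eqref{eq:key}, $Z$ contains every vector with an infinite staircase. It is invariant under scaling. It is closed in $U$, because the product of $\cat{\bb}{w(a_0)/v(a_0)}$ with a fixed exceptional class depends continuously on $\bb$.

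Let $\bb\in Z$ be integral and primitive. If $a_0$ is irrational, then $V\leq9$ by Proposition \ref{prop:divides} and Lemma \ref{lem:list}. If $a_0=p/q$, Proposition \ref{prop:rational} gives an integer $k$ such that $\cat{k\bb}{2W}$ is primitive and $kP=2(p+q)$. Then $k$ is odd and $P$ is even. So $Z$ contains no primitive integral vector with $V>9$ and $P$ odd. The rays through such vectors are dense in $U$: rescale a given vector so that $b$ is a large prime, round the $b_i$ to integers, and change $b_1$ by one if necessary. Hence $Z$ has empty interior.
\end{proof}


\section{Sums of Fractional Parts}\label{sec:frac}

This section proves Theorem \ref{thm:main2}. We first show that the means of $S(\theta,n)$ and $S(\theta',n)$ drift at opposite rates. A one-sided bound on their sum then gives a bound on the mean of its absolute value, which we exclude by Fourier analysis. For $x>0$, set
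\[
M(\theta,x)=\frac1x\int_0^xS(\theta,u)\,du .
\]
For irrational $\theta$ we have $M(\theta+1,x)=M(\theta,x)=-M(-\theta,x)$. We write $\|\cdot\|$ for the distance to the nearest integer. Estimates are for $x\to\infty$, with constants depending on $\theta$.

\subsection{Reciprocity}
The following is an averaged form of a classical transformation formula; see \cite{HL}.

\begin{lemma}\label{lem:recip}
Let $\theta>0$ be a quadratic irrational, and put $r(\theta)=(\theta+\theta^{-1}-3)/12$. Then
\[
M(\theta,x)+M(1/\theta,\theta x)=-r(\theta)+O(x^{-1/2}).
\]
\end{lemma}

\begin{proof}
Let $m=\lfloor u\rfloor$ and $n=\lfloor\theta u\rfloor$. Counting the lattice points of $[1,m]\times[1,n]$ on each side of the line $j=\theta i$ gives $\sum_{i\leq m}\lfloor i\theta\rfloor+\sum_{j\leq n}\lfloor j/\theta\rfloor=mn$. Since $m+\frac12=u-\psi(u)$ and $n+\frac12=\theta u-\psi(\theta u)$, we obtain
\begin{align*}
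S(\theta,u)+S(1/\theta,\theta u)&=\frac{\theta m(m+1)}2+\frac{n(n+1)}{2\theta}-\frac{m+n}2-mn\\
&=\frac{\big(\theta\psi(u)-\psi(\theta u)\big)^2}{2\theta}+\frac14-\frac{\theta+\theta^{-1}}8 .
\end{align*}
Average this over $u\in[0,x]$. Both $\psi(u)^2$ and $\psi(\theta u)^2$ have average $\frac1{12}+O(1/x)$, which produces the constant $-r(\theta)$. It remains to bound the cross term. We have
\[
\int_0^x\psi(u)\psi(\theta u)\,du=\sum_{0\leq j<\lfloor x\rfloor}g(j\theta)+O(1),\qquad g(z)=\int_0^1\psi(u)\psi(z+\theta u)\,du .
\]
The function $g$ is continuous and $1$-periodic. Its Fourier coefficients are $\hat g(0)=0$ and
\[
\hat g(k)=\hat\psi(k)\int_0^1\psi(u)e^{2\pi ik\theta u}\,du=O(k^{-2}).
\]
As $\theta$ is a quadratic irrational, $\|k\theta\|^{-1}=O(|k|)$. Summing geometric series, we find that $\sum_jg(j\theta)$ is $O\big(\sum_{k\geq1}k^{-2}\min(x,k)\big)=O(\log x)$. So the cross term has average $O(x^{-1/2})$.
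\end{proof}

\subsection{Cancellation of the Means}
The logarithmic growth of $M(\theta,x)$ is classical \cite{Hecke,HL,Beck}. We derive it in a form which displays the effect of conjugation.

\begin{prop}\label{prop:mean}
If $\theta,\theta'$ are conjugate real quadratic irrationals, then $M(\theta,x)+M(\theta',x)=O(1)$.
\end{prop}

\begin{proof}
Consider the negative continued fraction
\[
\theta_0=\theta,\qquad\theta_j=n_j-\frac1{\theta_{j+1}},\qquad n_j=\lceil\theta_j\rceil .
\]
By reduction theory \cite[\S13]{Zagier}, there are $J,h\geq1$ such that $\theta_{j+h}=\theta_j$ and $\theta_j>1>\theta_j'>0$ for all $j\geq J$. Put $\varepsilon=\theta_{J+1}\cdots\theta_{J+h}>1$. Since $\theta_{j+1}(\Z+\Z\theta_j)=\Z+\Z\theta_{j+1}$, multiplication by $\varepsilon$ is an automorphism of the lattice $\Z+\Z\theta_J$. So $\varepsilon$ is a unit, and its conjugate, being positive, is $\varepsilon'=1/\varepsilon$.

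We have $M(\theta_j,x)=-M(1/\theta_{j+1},x)$. Lemma \ref{lem:recip} thus gives
\begin{equation}\label{eq:step}
M(\theta_j,x)=M(\theta_{j+1},x/\theta_{j+1})+r(\theta_{j+1})+O(x^{-1/2}).
\end{equation}
The conjugates satisfy the same recursion $\theta'_j=n_j-1/\theta'_{j+1}$, so \eqref{eq:step} also holds for them when $j\geq J$. The sum of the constants over a period is
\[
\Phi=\sum_{j=J+1}^{J+h}r(\theta_j)=\frac1{12}\sum_{j=J+1}^{J+h}(n_j-3)=\sum_{j=J+1}^{J+h}r(\theta'_j).
\]
Going once around the period, we obtain
\begin{align*}
M(\theta_J,x)&=M(\theta_J,x/\varepsilon)+\Phi+O(x^{-1/2}),\\
M(\theta'_J,x)&=M(\theta'_J,\varepsilon x)+\Phi+O(x^{-1/2}).
\end{align*}
The errors are summable along geometric progressions, and $M$ is locally bounded in $x$. Therefore
\[
M(\theta_J,x)=\frac{\Phi\log x}{\log\varepsilon}+O(1),\qquad M(\theta'_J,x)=-\frac{\Phi\log x}{\log\varepsilon}+O(1).
\]
For $j<J$, Lemma \ref{lem:recip} and the oddness of $M$ give $M(\theta'_j,x)=M(\theta'_{j+1},x/|\theta'_{j+1}|)+O(1)$, whatever the sign of $\theta'_{j+1}$. With \eqref{eq:step}, this transfers the two asymptotic formulas to $\theta$ and $\theta'$. Their leading terms cancel.
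\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}
We use the familiar principle that bounded ergodic sums give a solution of the cohomological equation, whose Fourier coefficients can then be examined; compare \cite{Petersen}.

Let $\Sigma(n)=S(\theta,n)+S(\theta',n)$. Replacing $\theta$ by $-\theta$ changes the sign of $\Sigma$, so it suffices to rule out an upper bound $\Sigma\leq C$ with $C\geq0$. Such a bound gives $|\Sigma|\leq2C-\Sigma$. For a positive integer $x$, the mean of $\Sigma(0),\ldots,\Sigma(x-1)$ is $M(\theta,x)+M(\theta',x)$. By Proposition \ref{prop:mean} there is a constant $C_1$ with
\begin{equation}\label{eq:L1}
\frac1x\sum_{j=0}^{x-1}|\Sigma(j)|\leq C_1\qquad\mbox{for all }x\geq1 .
\end{equation}

Write $\theta+\theta'=l/D$ in lowest terms, so that $D\geq2$. Let $G=\R/\Z\times\Z/D\Z$, with Haar probability measure $dg$, and let $\tau=(\theta,1)\in G$. As $\theta$ is irrational, every non-trivial character $\chi$ of $G$ has $\chi(\tau)\neq1$, and the multiples of $\tau$ are equidistributed. Define
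\[
f(z,j)=\psi(z)+\psi(jl/D-z),\qquad f_n(g)=\sum_{i=1}^nf(g+i\tau).
\]
Then $f(j\tau)=\psi(j\theta)+\psi(j\theta')$, so $f_n(j\tau)=\Sigma(j+n)-\Sigma(j)$. The function $|f_n|$ is bounded and has finitely many discontinuities. By equidistribution and \eqref{eq:L1},
\[
\int_G|f_n|\,dg=\lim_{x\to\infty}\frac1x\sum_{j=0}^{x-1}|\Sigma(j+n)-\Sigma(j)|\leq2C_1\qquad\mbox{for all }n .
\]
Hence the signed measures $\frac1H(f_1+\cdots+f_H)\,dg$ have a weak-$*$ subsequential limit $\nu$, which is a finite signed measure.

Let $\chi$ be a non-trivial character and $\zeta=\chi(\tau)$. Then $\hat f_n(\chi)=\hat f(\chi)\zeta(1-\zeta^n)/(1-\zeta)$, and averaging over $n$ gives
\begin{equation}\label{eq:nu}
\hat\nu(\chi)=\frac{\zeta}{1-\zeta}\,\hat f(\chi).
\end{equation}
Let $\tau_*$ denote push-forward under translation by $\tau$. As $f$ has mean zero, \eqref{eq:nu} says that $\tau_*\nu-\nu=f\,dg$. So the singular part of $\nu$ is invariant under $\tau_*$. An invariant measure has vanishing Fourier coefficients at all non-trivial characters, and is thus a multiple of $dg$. It follows that the singular part is zero, and $\nu$ is absolutely continuous. By the Riemann--Lebesgue lemma,
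\begin{equation}\label{eq:RL}
\hat\nu(\chi_k)\longrightarrow0\quad\mbox{as }k\to\infty,\qquad\mbox{where }\chi_k(z,j)=e^{2\pi ikz}.
\end{equation}

On the other hand, if $k>0$ is not divisible by $D$, then
\[
\hat f(\chi_k)=\hat\psi(k)+\hat\psi(-k)\cdot\frac1D\sum_{j=0}^{D-1}e^{-2\pi ikjl/D}=\hat\psi(k)=-\frac1{2\pi ik}.
\]
The denominators $k$ of the convergents of $\theta$ satisfy $\|k\theta\|<1/k$. Consecutive denominators are coprime, so infinitely many of them are not divisible by $D$. For these, \eqref{eq:nu} gives
\[
|\hat\nu(\chi_k)|=\frac1{2\pi k\,|1-e^{2\pi ik\theta}|}\geq\frac1{4\pi^2k\|k\theta\|}>\frac1{4\pi^2}.
\]
This contradicts \eqref{eq:RL}, and Theorem \ref{thm:main2} follows.\hfill$\Box$


\end{document}
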